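# Exact local limit theorems on relatively hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dussaule classified the return probabilities of symmetric, finitely supported random walks on groups hyperbolic relative to virtually nilpotent subgroups, up to bounded multiplicative error. We prove exact asymptotics for all transition probabilities in every case of this classification. We extend the classification to amenable parabolic subgroups, where one further regime appears. We also prove the conjecture of Dussaule, Peigné and Tapie that spectrally positive recurrent walks satisfy $p_n(x,y)\sim C_{x,y}\rho^n n^{-3/2}$, with no assumption on the parabolic subgroups.

## 1. Introduction

Let $\Gamma$ be a finitely generated, non-elementary relatively hyperbolic group. Let $\mathcal P$ be a finite set of representatives of the conjugacy classes of its (infinite) maximal parabolic subgroups. Let $\mu$ be a symmetric probability measure whose finite support generates $\Gamma$, and let $|x|$ be the corresponding word length. Write $p_n(x,y)=\mu^{*n}(x^{-1}y)$. Let $\rho<1$ be the spectral radius and $\mathsf p\in\{1,2\}$ the period. Asymptotics of $p_n(x,y)$ are always taken along $n\equiv|x^{-1}y| \pmod{\mathsf p}$.

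The walk has **exact rate** $a_n$ if for all $x,y$ there is $C_{x,y}>0$ such that
$$p_n(x,y)\sim C_{x,y}\,\rho^n a_n .$$

The series $G(x)=\sum_n\rho^{-n}p_n(e,x)$ converges [W, Theorem 7.8]. The walk is *divergent* if $\sum_xG(x)^2=\infty$, and *convergent* otherwise. It is *spectrally positive recurrent* if it is divergent and
$$\sum_{h,h'\in H}G(h)G(h^{-1}h')G(h')<\infty\qquad\text{for all }H\in\mathcal P. \tag{1}$$

Let $\mu_H$ be the first return kernel of $\mu/\rho$ to $H$. The walk is *spectrally degenerate* along $H$ if $\mu_H$ has spectral radius $1$. For amenable $H$, this means that $\mu_H$ is a probability measure. Let $\mathcal D\subset\mathcal P$ be the set of subgroups along which the walk is spectrally degenerate. Let $d_H$ be the degree of polynomial growth of $H$, with $d_H=\infty$ if $H$ is not virtually nilpotent. Put $d=\min_{H\in\mathcal D}d_H$, with $\min\emptyset=\infty$.

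### Previous results

Exact rates were known in the following cases.

* Hyperbolic groups, with rate $n^{-3/2}$ (Gouëzel–Lalley [GL], Gouëzel [G]).
* Walks with $\mathcal D=\emptyset$, with rate $n^{-3/2}$ (Dussaule [D2]).
* Convergent walks with virtually abelian parabolic subgroups, with rate $n^{-d/2}$ (Dussaule–Peigné–Tapie [DPT1]).
* Adapted walks on free products of two virtually nilpotent groups ([DPT2], [D3, §9.3], following Woess, Cartwright and Candellero–Gilch).

Two-sided bounds on $p_n(e,e)$ were proved for spectrally positive recurrent walks in [D1]. In [D3] they were proved for the remaining divergent walks with amenable parabolic subgroups, and for convergent walks with virtually nilpotent parabolic subgroups.

### New results

**Theorem A.** *Every spectrally positive recurrent walk has exact rate $n^{-3/2}$. The parabolic subgroups are arbitrary.*

This was conjectured in [DPT1, §1].

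**Theorem B.** *Suppose that the parabolic subgroups are amenable. Then $d\ge5$, and the walk has the following exact rate.*

| Case | Exact rate |
|---|---|
| divergent, $7\le d\le\infty$ | $n^{-3/2}$ |
| divergent, $d=6$ | $n^{-3/2}(\log n)^{-1/2}$ |
| divergent, $d=5$ | $n^{-5/3}$ |
| convergent, $d<\infty$ | $n^{-d/2}$ |

For virtually nilpotent parabolic subgroups these cases are exhaustive. Theorem B therefore replaces every two-sided bound in the main theorem of [D3] by an asymptotic equivalent, valid also off the diagonal.

The next theorem includes the remaining case of convergent walks with $d=\infty$, which is left open in [D3, §9.4]. For amenable $H\in\mathcal D$, let
$$\Psi_H(t)=e^{-t}\sum_{j\ge0}\frac{t^j}{j!}\,\mu_H^{*j}(e).$$
Let $\Phi_H(t)$ be the same quantity for a simple random walk on $H$.

**Theorem C.** *Suppose that the parabolic subgroups are amenable and the walk is convergent. Then $\mathcal D\neq\emptyset$, and there are constants $\beta_H\in[1,\infty)$, defined in Section 4, such that for every $\delta\in(0,1)$ and all large $n$ divisible by $\mathsf p$,*
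$$\sum_{H\in\mathcal D}\Psi_H\Big(\frac{(1+\delta)n}{\beta_H}\Big)\ \le\ \frac{p_n(e,e)}{\mathsf p\,\rho^n}\ \le\ \sum_{H\in\mathcal D}\Psi_H\Big(\frac{(1-\delta)n}{\beta_H}\Big).$$
*Moreover, $\Phi_H(Ct)\le\Psi_H(t)\le\Phi_H(t/C)$ for some constant $C$.*

For example, suppose that the groups in $\mathcal D$ are polycyclic of exponential growth. The classical estimate $\log\Phi_H(t)\asymp-t^{1/3}$ of Varopoulos and Alexopoulos then gives $\log(\rho^{-2n}p_{2n}(e,e))\asymp-n^{1/3}$. When $d=\infty$, Theorem C is sharp up to a factor $1+o(1)$ in time, and we do not claim an asymptotic equivalent.

### Method

For divergent walks we follow the differential equation strategy of [GL]. In place of automata and transfer operators, we use Sullivan's shadow argument and an invariant measure on triples. A similar measure appears in Ledrappier–Lim [LL].

For convergent walks we approximate the resolvent in operator norm by resolvents on the parabolic subgroups. This uses a Haagerup-type inequality in the spirit of Druţu–Sapir [DS]. We also borrow random barriers from [G] and comparison of Dirichlet forms from Pittet–Saloff-Coste [PS].

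## 2. Preliminaries

### 2.1. Operators and Tauberian theory

We identify functions on $\Gamma$, and elements of $\Gamma$, with left convolution operators on $\ell^2(\Gamma)$. **Products of functions are convolutions.** Thus $g^2(x)$ is a value of $g*g$, whereas $g(x)^2$ is the square of a number.

Let $\tau(A)=\langle A\delta_e,\delta_e\rangle$ be the trace of the group von Neumann algebra. We extend it to matrices over this algebra by summing over the diagonal. Write $|f|_p$ for $\ell^p$ norms, $\|A\|_p=\tau(|A|^p)^{1/p}$, and $\|A\|=\|A\|_\infty$ for the operator norm. Then $\|f\|_p\le\|f\|\le|f|_1$.

For self-adjoint $A$, put $n_A(\lambda)=\tau(\mathbf 1_{[\lambda,\infty)}(A))$. We use Hölder's inequality for $\|\cdot\|_p$, and the min–max principle: $A\le A'$ implies $n_A\le n_{A'}$. See [FK] for both.

Put $\Delta=\rho-\mu\ge0$ and $N(t)=\tau(\mathbf 1_{[0,t]}(\Delta))$. For $0\le s\le s_0:=1-\rho$, put $z=\rho+s$ and
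$$g_s=\sum_{n\ge0}z^{-n-1}\mu^n,\qquad g_s(x,y)=g_s(x^{-1}y),\qquad I(s)=\sum_xg_s(x)^2 .$$
For $s>0$ we have $g_s=(s+\Delta)^{-1}$, $\|g_s\|=1/s$ and $\partial_sg_s=-g_s^2$. As $s\downarrow0$, the function $g_s$ increases to $g_0=G/\rho$. Constants $C,c$, and those implicit in $\asymp$, never depend on $s$.

Since $1+\frac12(x+x^{-1})\ge0$, there is a positive measure $\sigma_x$ such that
$$\int F\,d\sigma_x=\tau\big(F(\Delta)(1+\tfrac12(x+x^{-1}))\big).$$

Let $p_n^+$ be the convolution kernel of $\mu^n\mathbf 1_{[0,\rho]}(\mu)$. Then
$$p_n(e,x)=\mathsf p\,p_n^+(x)+O(\rho^ne^{-cn})\qquad(n\equiv|x|\bmod\mathsf p).\tag{2}$$
Indeed, if $\mathsf p=2$, multiplication by $(-1)^{|x|}$ conjugates $\mu$ to $-\mu$. If $\mathsf p=1$, take an odd $k$ with $c_0=\mu^k(e)>0$. The operator $\mu^k-c_0$ has a nonnegative kernel, so its norm is the top of its spectrum, $\rho^k-c_0$. Hence $-\rho$ is not in the spectrum of $\mu$.

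**Lemma 1.** *Let $\phi:\Gamma\to(0,\infty)$ satisfy $\phi(e)=1$, let $\alpha>0$, and let $\Lambda$ be positive and slowly varying. Either of the following, assumed for all $x$, implies the exact rate $n^{-\alpha}\Lambda(n)$.*

*(a) $\sigma_x[0,t]\sim(1+\phi(x))\,t^\alpha\Lambda(1/t)$ as $t\to0$.*

*(b) $\alpha<2$ and $g_s^2(x)\sim\phi(x)\,s^{\alpha-2}\Lambda(1/s)$ as $s\to0$.*

*Proof.* We have $p_n^+(e)+p_n^+(x)=\int_{[0,\rho]}(\rho-t)^nd\sigma_x(t)$. Under (a), Karamata's theorem [BGT, §1.7] shows that this is equivalent to $c(1+\phi(x))\rho^nn^{-\alpha}\Lambda(n)$, with $c$ independent of $x$. Subtract half of the same relation for $x=e$, and use (2).

For (b), let $\hat\sigma_x$ be the Laplace transform of $\sigma_x$. Then
$$g_s^2(e)+g_s^2(x)=\int_0^\infty e^{-sv}v\,\hat\sigma_x(v)\,dv.$$
Apply Karamata's theorem, then the monotone density theorem in the variable $v^2$, then Karamata's theorem again. This gives (a), up to a constant factor depending only on $\alpha$. ∎

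### 2.2. Geometry

Let $\operatorname{dist}$ be the word metric. The words "within" and "close" refer to this metric. Let $\hat d$ be the metric of the Cayley graph $\hat\Gamma$ for $\operatorname{supp}\mu\cup\bigcup_{H\in\mathcal P}H$. This graph is hyperbolic, and $\Gamma$ acts on it non-elementarily. Write $\ell(x)=\hat d(e,x)$, write $[x,y]$ for the vertex set of a geodesic of $\hat\Gamma$, and let $(x|y)$ be the Gromov product of $\hat d$ at $e$.

A *coset* means a set $Y=aH$ with $H\in\mathcal P$. Each $H$ is finitely generated and undistorted, and stabilizers of distinct cosets have finite intersection [O]. Choose nearest point projections $\pi_Y$ for the word metric, with $\pi_{aY}(ax)=a\pi_Y(x)$. Put $\operatorname{dist}_Y(x,y)=\operatorname{dist}(\pi_Yx,\pi_Yy)$.

There is $D_0\ge1$ with the following two properties.

**(G1)** Each vertex on a side of a geodesic triangle of $\hat\Gamma$ is within $D_0$ of one of the other two sides [O, Theorem 3.26].

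**(G2)** If $[x,y]$ meets $Y$, its first vertex in $Y$ is within $D_0$ of $\pi_Yx$. If $\operatorname{dist}_Y(x,y)\ge D_0$, then $[x,y]$ has an edge with both ends in $Y$. If $Y'\ne Y$, then $\operatorname{diam}\pi_Y(Y')\le D_0$. See [S, Lemmas 1.13 and 1.15, and property (AP3)].

In particular, $\operatorname{dist}_Y(x,y)\le D_0$ whenever $\operatorname{dist}(x,y)=1$. The triangle inequality also gives:

**(G3)** Every $v\in[x,y]$ satisfies $\ell(v)\ge(x|y)$. If $v\in[e,x]$ is within $D$ of $[e,y]$, then $\ell(v)\le(x|y)+D$.

Say that $v$ is *$D$-between* $x$ and $y$ if it is within $D$ of some $[x,y]$. By (G1), it is then within $D+D_0$ of every $[x,y]$. A *$D$-centre* of a triple is a point that is $D$-between each of its three pairs. Fix $L=4D_0$. A triple is *wide along $Y$* if its three projections to $Y$ are at mutual distance at least $L$.

**Lemma 2.** *There are constants $D_1,D_2$ and a finite set $A\subset\Gamma$ such that the following hold.*

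*(a) If $v$ is $D$-between $x$ and $y$, and $(x|x')>\ell(v)+D+D_0$, then $v$ is $(D+D_0)$-between $x'$ and $y$.*

*(b) For all $x,y$ there is $a\in A$ such that $e$ is $D_2$-between $x$ and $ay$.*

*(c) If $Y\neq Y'$, there is a partition $\Gamma=Z\sqcup Z'$ such that $\pi_Y(Z)$ and $\pi_{Y'}(Z')$ have diameter at most $3D_0$.*

*(d) A triple is wide along at most one coset. If it is wide along none, it has a $D_1$-centre.*

*Proof.* (a) Apply (G1) to the triangle $x,x',y$ and a vertex of $[x,y]$ within $D$ of $v$. The side $[x,x']$ is excluded by (G3).

(b) Let $A$ consist of the $k$-th powers of three independent loxodromic elements. By hyperbolicity, there is $C$ independent of $k$ such that at most one $a\in A$ has $(x|a)>C$, and at most one has $(a^{-1}|y)>C$. Choose $a$ with neither property. By (G1), a middle vertex of $[e,a]$ is within $2D_0$ of $[e,x]\cup[x,ay]\cup[ay,a]$. If $k$ is fixed large enough, (G3) excludes the first and last sides.

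(c) Take a shortest path in $\hat\Gamma$ from $x$ to $Y\cup Y'$. It has no edge in either coset. If it ends in $Y'$, then $\pi_Yx$ is within $D_0$ of $\pi_Y(Y')$, and we put $x$ in $Z$. Otherwise the symmetric statement holds, and we put $x$ in $Z'$.

(d) Uniqueness follows from (c), since two of the three points lie in the same part.

Suppose that $(x_1,x_2,x_3)$ is not wide. Let $v$ be the last vertex of $[x_1,x_2]$ within $D_0$ of $[x_1,x_3]$. If $v=x_2$, it is a centre. Otherwise the next vertex $v'$ is within $D_0$ of $[x_2,x_3]$. If $\operatorname{dist}(v,v')\le2L+2D_0$, then $v$ is again a centre.

In the remaining case, $v$ and $v'$ lie in a coset $Y$, within $D_0$ of $\pi_Yx_1$ and $\pi_Yx_2$ respectively. Hence $\operatorname{dist}_Y(x_1,x_2)>2L$. Since the triple is not wide, $\pi_Yx_3$ is within $L$ of one of these two projections, and farther than $L$ from the other. By (G2), either $[x_3,x_2]$ passes within $L+2D_0$ of $v$, or $[x_3,x_1]$ passes within $L+2D_0$ of $v'$. So $D_1=2L+3D_0$ works in all cases. ∎

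For small $\eta>0$, the usual chain construction gives a metric $d_*$ on $\Gamma$ with $d_*(x,y)\asymp e^{-\eta(x|y)}$ for $x\ne y$. Its completion $\overline\Gamma$ is a Polish space, on which $\Gamma$ acts by bi-Lipschitz maps.

### 2.3. Known Green function estimates

Decomposing paths at their first visit to $v$ gives
$$g_s(x,v)g_s(v,y)\le Cg_s(x,y).\tag{3}$$
We use the following results, which are uniform in $s\in[0,s_0]$. The first two are the relative Ancona inequalities of Dussaule–Gekhtman [DG], as stated in [D2, §2].

**(A1)** If $v$ is $D$-between $x$ and $y$, then $g_s(x,y)\le C_D\,g_s(x,v)g_s(v,y)$.

**(A2)** Fix $D$. If $[x,y]$ and $[x',y']$ both pass within $D$ of $n$ distinct points, in the same order, then
$$\frac{g_s(x,y)\,g_s(x',y')}{g_s(x',y)\,g_s(x,y')}\to1\quad\text{uniformly as }n\to\infty.$$

**(A3)** The sums $\sum_{\ell(x)=n}g_0(x)^2$ are bounded in $n$. Also, $\tau(g_s^3)\ge cI(s)^3$ for $s>0$. See [D1, Lemma 5.4 and Proposition 5.6].

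Put $\Theta_s(x,y)=g_s(x,y)/(g_s(x)g_s(y))$. Suppose that $(x|y)\le D$. By (G1) and (G3), the vertices $v\in[e,x]$ with $D+D_0<\ell(v)<(x|x')-D_0$ are close to both $[x,y]$ and $[x',e]$. So (A2) gives
$$\frac{\Theta_s(x',y)}{\Theta_s(x,y)}\to1\quad\text{as }(x|x')\to\infty,\text{ uniformly in }s\text{ and for }(x|y)\le D.\tag{4}$$

For $H\in\mathcal P$, the set $T_H=\pi_H^{-1}(e)$ is a transversal of $H\backslash\Gamma$. By (G2), (A1) and (3), for $a,b\in T_H$ and $h\in H$,
$$g_s(a,hb)\asymp g_s(a)g_s(h)g_s(b)\qquad\text{if }|h|\ge D_0,\text{ or }a=e,\text{ or }b=e.\tag{5}$$

Put $W_s(x_1,x_2,x_3)=g_s(x_1,x_2)g_s(x_2,x_3)g_s(x_3,x_1)$. Then $\tau(g_s^3)$ is the sum of $W_s$ over the $\Gamma$-orbits in $\Gamma^3$. By Lemma 2(d), the orbits of wide triples are represented, exactly once each, by
$$(a,\ h_1b,\ h_1h_2c),\qquad H\in\mathcal P,\quad a,b,c\in T_H,\quad h_i\in H,\quad |h_i|\ge L,\quad h_1h_2h_3=e.\tag{6}$$
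On this representative, $W_s=g_s(a,h_1b)\,g_s(b,h_2c)\,g_s(c,h_3a)$.

## 3. Divergent walks and Theorem A

In this section the walk is divergent, so $I(s)\to\infty$ as $s\to0$. The parabolic subgroups are arbitrary. Define probability measures on $\overline\Gamma$ by
$$\nu_s=I(s)^{-1}\sum_xg_s(x)^2\delta_x.$$

Call a family $F_s$ of functions on $\Gamma^k$ *regular* if it is uniformly bounded, uniformly equicontinuous for $d_*$, and converges pointwise to $F_0$ as $s\to0$. Such functions extend to $\overline\Gamma^k$ and converge uniformly on compact sets. Hence $\int F_s\,d\nu_s^{\otimes k}\to\int F_0\,d\nu^{\otimes k}$ along any sequence $s\to0$ on which $\nu_s\to\nu$ weakly.

By (3) and (4), the family $K_s(a,\cdot)=g_s(a,\cdot)/g_s(\cdot)$ is regular for each $a$. Moreover, $K_0(a,\cdot)\ge cg_0(a)$.

**Proposition 3.** *The measures $\nu_s$ converge weakly as $s\to0$. Consequently, $g_s^2(a)/I(s)$ has a limit $\phi(a)>0$ for every $a$.*

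*Proof.* **Tightness.** If $\ell(x)\ge n$, let $x_{[n]}$ be the vertex with $\ell(x_{[n]})=n$ on a chosen geodesic $[e,x]$. Then $d_*(x,x_{[n]})\le Ce^{-\eta n}$. By (A1) and (A3),
$$\nu_s\{x_{[n]}=w\}\le Cg_0(w)^2,\qquad \nu_s\{\ell(x)<n\}\le Cn/I(s).$$
The first bound is summable over $\{\ell(w)=n\}$. So for small $s$, all but an arbitrarily small part of the mass lies in a fixed finite union of $d_*$-balls of radius $Ce^{-\eta n}$. Every sequence $\nu_{s_j}$ with $s_j\to0$ is therefore tight.

Let $\nu$ be a limit point. The same bounds show that, for each Lipschitz $f\ge0$,
$$\int f\,d\nu\le C\sum_{\ell(w)=n}g_0(w)^2f(w)+O_f(e^{-\eta n}).\tag{7}$$
Since $a_*\nu_s=K_s(a,\cdot)^2\nu_s$, the limit $\nu$ is *conformal*: $a_*\nu=K_0(a,\cdot)^2\nu$ for all $a$.

**Shadows.** Let $\nu'$ be any conformal probability measure on $\overline\Gamma$. Let $\mathcal O(w)$ be the closure of the set of $x\in\Gamma$ such that $w$ is $D_2$-between $e$ and $x$. By Lemma 2(b), the closed sets $(wa)^{-1}\mathcal O(w)$, $a\in A$, cover $\Gamma$, and hence $\overline\Gamma$. One of them has $\nu'$-measure at least $1/\#A$. Conformality and (3) give
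$$\nu'(\mathcal O(w))\ge c\,g_0(w)^2,$$
with $c$ independent of $\nu'$ and $w$.

If $\ell(w)=n$, then $\mathcal O(w)$ lies in the $d_*$-ball of radius $Ce^{-\eta n}$ about $w$. The sets $\mathcal O(w)$ with $\ell(w)=n$ also have multiplicity bounded independently of $n$. Indeed, given $\xi\in\overline\Gamma$, choose $x\in\Gamma$ sufficiently near $\xi$. By Lemma 2(a), every such $w$ with $\xi\in\mathcal O(w)$ is within $D_2+2D_0$ of a fixed $[e,x]$. Only boundedly many $w$ with $\ell(w)=n$ have this property.

So (7) gives $\int f\,d\nu\le C\int f\,d\nu'+O_f(e^{-\eta n})$. Letting $n\to\infty$, we obtain $\nu\le C\nu'$, with $C$ independent of $\nu'$.

**Uniqueness.** Let $t\le1$ be maximal with $t\nu\le\nu'$. If $t<1$, then $(\nu'-t\nu)/(1-t)$ is a conformal probability measure. It therefore dominates $\nu/C$, contradicting maximality. So $\nu'=\nu$, and $\nu_s\to\nu$.

Finally, $g_s^2(a)/I(s)=\int K_s(a,\cdot)\,d\nu_s\to\int K_0(a,\cdot)\,d\nu>0$. ∎

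Put $Q(s)=\tau(g_s^3)/I(s)^3$.

**Proposition 4.** *If (1) holds, then $Q(s)$ has a finite positive limit as $s\to0$.*

*Proof.* Let $\mathcal T_D\subset\Gamma^3$ be the set of triples having $e$ as a $D$-centre. We first show that $a\mathcal T_D$ meets $\mathcal T_D$ for only finitely many $a$.

Suppose that $e$ and $a$ are both $D$-centres of a triple. Orient each side so that a vertex close to $e$ comes no later than a vertex close to $a$. A triangle is not bipartite, so some corner $x$ is the start of one side and the end of another. With $g=g_{s_0}$, (A1) gives
$$g(x,a)\le C_D\,g(x,e)g(a),\qquad g(x,e)\le C_D\,g(x,a)g(a).$$
Thus $g(a)\ge1/C_D$. Since $g\in\ell^2$, this leaves finitely many $a$.

Fix $D\ge D_1$. By Lemma 2(a), the sets $\mathcal T_D$ and $\Gamma^3\setminus\mathcal T_{D+2D_0}$ are at positive $d_*$-distance. Choose a Lipschitz function $\psi:\Gamma^3\to[0,1]$ equal to $1$ on the first set and $0$ on the second. Put
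$$\chi(\mathbf x)=\frac{\psi(\mathbf x)}{\max\big(1,\sum_a\psi(a^{-1}\mathbf x)\big)}.$$
Where $\psi\ne0$, the sum can be restricted to a fixed finite set. So $\chi$ is Lipschitz. The sum of $\chi$ over an orbit is at most $1$, and it equals $1$ if the triples of that orbit have a $D$-centre. Define
$$Q_D(s)=I(s)^{-3}\sum_{\mathbf x\in\Gamma^3}\chi(\mathbf x)W_s(\mathbf x)=\int\chi(\mathbf x)\,\Theta_s(x_1,x_2)\Theta_s(x_2,x_3)\Theta_s(x_3,x_1)\,d\nu_s^{\otimes3}(\mathbf x).$$
The integrand is a regular family, by (A1) and (4). So $Q_D(s)$ has a finite limit as $s\to0$.

An orbit without a $D$-centre is wide. Its representative (6) has $|h_1|>D-D_0$, since otherwise $e$ would be a $D$-centre by (G2). Using (5) and summing over $a,b,c$, we get
$$0\le Q(s)-Q_D(s)\le C\sum_{H\in\mathcal P}\ \sum_{\substack{h_1h_2h_3=e\\|h_1|>D-D_0}}g_0(h_1)g_0(h_2)g_0(h_3),$$
with $C$ independent of $D$. By (1), the right side tends to $0$ as $D\to\infty$. Hence $Q(s)$ has a finite limit, which is positive by (A3). ∎

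Put $m=m(s)=g_0(e)-g_s(e)=\int_0^sI(t)\,dt$.

**Lemma 5.** *Suppose that, as $s\to0$, $Q(s)$ is equivalent to a positive multiple of $1$, of $m^{-1/2}$, or of $\log(1/m)$. Then the exact rate is, respectively, $n^{-3/2}$, $n^{-5/3}$, or $n^{-3/2}(\log n)^{-1/2}$.*

*Proof.* We have $m'=I$ and $I'=-2\tau(g_s^3)$. So the inverse function $s(m)$ satisfies
$$s'(m)=1/I,\qquad s''(m)=2Q,\qquad s(0+)=s'(0+)=0.$$
Integrate twice. With $c$ denoting various positive constants, the three cases give:

* $s'\sim cm$ and $s\sim cm^2$, so $I\sim cs^{-1/2}$;
* $s'\sim cm^{1/2}$ and $s\sim cm^{3/2}$, so $I\sim cs^{-1/3}$;
* $s'\sim cm\log(1/m)$ and $s\sim cm^2\log(1/m)$, so $I\sim c\,(s\log(1/s))^{-1/2}$.

Apply Proposition 3 and Lemma 1(b). ∎

Proposition 4 and Lemma 5 prove **Theorem A**.

## 4. Amenable parabolic subgroups

Fix an amenable $H\in\mathcal P$, and write $T=T_H$ and $\pi=\pi_H$. The walk may be convergent or divergent. Later we add a subscript $H$ to the objects defined here.

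### 4.1. First entrance

Give a path $x_0,\dots,x_n$ the weight $z^{-n}\prod_i\mu(x_{i-1}^{-1}x_i)$. The total weight of the paths from $x$ to $y$ is $zg_s(x,y)$. Let $zg_s^\circ(x,y)$ be the total weight of those that avoid $H$. Let $f_s^x(h)$ be the total weight of the paths from $x$ that meet $H$ only at their endpoint $h$. Put
$$u_s(x)=|f_s^x|_1,\qquad q_s=\sum_y\mu(y)f_s^y,\qquad k_s=g_s|_H,\qquad\beta(s)=\sum_{a\in T}u_s(a)^2 .$$
The constant in Theorem C is $\beta_H=\beta(0)$.

The function $u_s$ is left $H$-invariant and equals $1$ on $H$. The measure $q_s$ is symmetric, its support generates $H$, and it increases to $q_0=\rho\mu_H$ as $s\downarrow0$. Decomposing paths at their visits to $H$ gives
$$k_s=\sum_nz^{-n-1}q_s^n,\qquad g_s(a,\cdot)|_H=f_s^ak_s,\qquad g_s(a,hb)=g_s^\circ(a,hb)+\big(f_s^ak_s(f_s^b)^*\big)(h).\tag{8}$$

For $s>0$, amenability gives $|k_s|_1=\|k_s\|\le\|g_s\|=1/s$. Therefore $\varepsilon(s):=z-|q_s|_1$ equals $1/|k_s|_1$. The function $\varepsilon$ is continuous at $0$, and $H\in\mathcal D$ exactly when $\varepsilon(0)=0$.

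By (8), $\sum_hg_s(a,h)=u_s(a)|k_s|_1$. Also, $|k_s|_2\asymp1$ by (A3). Together with (5), this gives
$$u_s(a)\asymp g_s(a)\quad(a\in T),\qquad\beta(s)\asymp I(s).\tag{9}$$
These estimates extend to $s=0$ by monotone convergence. Finally,
$$-\partial_s|k_s|_1=\sum_xg_s(x)\sum_{h\in H}g_s(x,h)=\beta(s)\,|k_s|_1^2,$$
so that
$$\varepsilon'(s)=\beta(s).\tag{10}$$

**Lemma 6.** *Uniformly in $s\in[0,s_0]$ and $a,b\in T$,*
$$\sum_{h\in H}|h|^2f_s^a(h)\le Cu_s(a),\qquad\sum_{h\in H,\ |h|\ge L}g_s^\circ(a,hb)\le Cu_s(a)u_s(b).$$
*In particular, $q_0$ has a finite second moment.*

*Proof.* **A barrier.** Let $Z=\{x:|\pi x|<D_0\}$ and $\Omega_\theta=\{x\in\Gamma:d_*(x,Z)\le\theta\}$. If $(x|y)>1$, then $[x,y]$ avoids $H$, so $\operatorname{dist}_H(x,y)<D_0$. Hence there is $\theta_0>0$ such that $|\pi x|\le2D_0$ on $\Omega_\theta$ for all $\theta<\theta_0$.

Let $\partial\Omega_\theta$ be the outer vertex boundary for the word metric. The $d_*$-distance from $y$ to its neighbours is at most $Ce^{-\eta\ell(y)}$. By (A3),
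$$\int_0^{\theta_0}\sum_{y\in\partial\Omega_\theta}g_0(y)^2\,d\theta\le C\sum_ye^{-\eta\ell(y)}g_0(y)^2<\infty.$$
Fix $\Omega=\Omega_\theta$ such that $\sum_{y\in\partial\Omega}g_0(y)^2<\infty$. On $\partial\Omega$ we have $D_0\le|\pi y|\le3D_0$.

**Barrier crossings.** Off $H$, the numbers $\mu(x^{-1}y)u_s(y)/(zu_s(x))$ are transition probabilities. Let $(X_n)$ be this Markov chain, stopped at the time $\zeta$ when it hits $H$. Put $t_0=0$, and let $t_{j+1}$ be the first exit time from $\pi(X_{t_j})\Omega$ after $t_j$. During $[t_j,t_{j+1}]$, the projection stays within $3D_0$ of $\pi(X_{t_j})$. Put $J=\#\{j:t_j<\zeta\}$.

For $a\in T$ and $y\in\partial\Omega$, (5) and (9) give
$$\mathbb P_a(t_1<\zeta,\ X_{t_1}=y)\le zg_s(a,y)\frac{u_s(y)}{u_s(a)}\le Cg_0(y)^2.$$
Choose a finite subset of $\partial\Omega$ outside which these bounds sum to at most $1/2$. From this finite set, the chain hits $H$ in at most $n_0$ steps with probability at least $c>0$, where $n_0$ and $c$ do not depend on $s$. Since $t_{n_0+1}\ge t_1+n_0$, we get $\mathbb P_a(t_{n_0+1}<\zeta)\le1-c/2$. By $H$-invariance and the strong Markov property, $J$ has an exponential tail, uniformly in $a$ and $s$.

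**The two bounds.** We have $\mathbb P_a(\zeta<\infty,X_\zeta=h)=f_s^a(h)/u_s(a)$ and $|X_\zeta|\le3D_0J$. This proves the first bound.

The expected number of visits to $\{hb:|h|\ge L\}$ before $\zeta$ is
$$z\frac{u_s(b)}{u_s(a)}\sum_{|h|\ge L}g_s^\circ(a,hb).$$
The distances $\operatorname{dist}(\pi X_{t_j},h)$ start at $|h|\ge L$ and change by at most $3D_0$ at each step. So each such visit to $hb$ occurs at or after a time $t_j<\zeta$ with
$$L\le\operatorname{dist}(\pi X_{t_j},h)\le L+3D_0.$$
Given $X_{t_j}=x$, boundedly many $h$ satisfy this condition. For each of them, the expected number of visits to $hb$ from time $t_j$ on is at most $zg_s(x,hb)u_s(b)/u_s(x)$. By (5) and (9), this is at most $Cu_s(b)^2$. The total expectation is thus at most $C\,\mathbb E_a[J]\,u_s(b)^2$, which proves the second bound. ∎

### 4.2. Dirichlet forms

For a finite symmetric measure $q$ on $H$, put
$$\Delta_q=|q|_1-q=\tfrac12\sum_hq(h)(1-h)^*(1-h).$$
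Suppose that the support of $q$ generates $H$. By undistortion, each $h$ is a word of length $O(|h|)$ in a fixed finite subset of the support. Telescoping gives
$$(1-h)^*(1-h)\le C_q|h|^2\Delta_q.\tag{11}$$
A constant that works for $q$ also works for every larger measure. In particular, one constant works for all $q_s$.

Write $\Delta_H=\Delta_{q_0}$ and $N_H(t)=\tau(\mathbf 1_{[0,t]}(\Delta_H))$. By Lemma 6, $\sum_h|h|^2(q_0-q_s)(h)\to0$ as $s\to0$. So (8) and (11) give
$$k_s=(\varepsilon(s)+\Delta_{q_s})^{-1},\qquad\Delta_{q_s}\le\Delta_H\le(1+o(1))\Delta_{q_s}.\tag{12}$$
In the same way, if $q$ is a simple random walk on $H$, then
$$C^{-1}\Delta_q\le\Delta_H\le C\Delta_q.\tag{13}$$

**Lemma 7.** *If $d_H<\infty$, then $N_H(t)\sim c_Ht^{d_H/2}$ as $t\to0$, with $c_H>0$. If $d_H=\infty$, then $N_H(t)=O(t^\alpha)$ for every $\alpha$.*

*Proof.* Let $d_H<\infty$. By Alexopoulos [A, Corollary 1.17], a lazy, symmetric, finitely supported, generating walk on $H$ has return probabilities equivalent to $cn^{-d_H/2}$, with $c>0$.

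Let $q^{(j)}$ be the restriction of $q_0$ to $\{|h|\le j\}$, with $j$ large. Apply Alexopoulos's theorem and Karamata's theorem to the probability measure $1-\Delta_{q^{(j)}}/(2|q^{(j)}|_1)$, which is a positive operator. This gives
$$\tau(\mathbf 1_{[0,t]}(\Delta_{q^{(j)}}))\sim c_jt^{d_H/2},\qquad c_j>0.$$
By (11) and the finite second moment, $\Delta_{q^{(j)}}\le\Delta_H\le(1+\delta_j)\Delta_{q^{(j)}}$ with $\delta_j\to0$. By min–max, the lower and upper limits of $t^{-d_H/2}N_H(t)$ both lie in $[c_j(1+\delta_j)^{-d_H/2},c_j]$. They are therefore finite and positive, and letting $j\to\infty$ shows that they are equal.

If $d_H=\infty$, return probabilities of simple random walk on $H$ decay faster than any power, by the theorems of Gromov and Varopoulos (see [W]). Now use (13) and min–max. ∎

By (12) and min–max, for every integer $j\ge1$,
$$\tau(k_s^j)\sim\int(\varepsilon(s)+t)^{-j}\,dN_H(t)\qquad(s\to0).\tag{14}$$
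Since $\tau(k_s^2)$ is bounded by (A3), Lemma 7 shows that $d_H\ge5$ for $H\in\mathcal D$.

### 4.3. Factorization along a coset

For $a,b\in T$, define a function on $H$ by $\kappa_s^{a,b}(h)=g_s(a,hb)$ if $|h|\ge L$, and $\kappa_s^{a,b}(h)=0$ otherwise.

**Lemma 8.** *For $s>0$, $1\le p\le\infty$ and $a,b\in T$,*
$$\|\kappa_s^{a,b}-u_s(a)u_s(b)k_s\|_p\le Cu_s(a)u_s(b)\,\|k_s\|_p^{1/2}.$$

*Proof.* By (11) and (12), $\|(1-h)k_s^{1/2}\|\le C|h|$. Hence
$$\|(1-h)k_s\|_p\le C|h|\,\|k_s^{1/2}\|_{2p}=C|h|\,\|k_s\|_p^{1/2}.$$
The probability measures $\omega_a=f_s^a/u_s(a)$ have uniformly bounded first moments, by Lemma 6. Therefore
$$\|\omega_ak_s\omega_b^*-k_s\|_p\le\|(\omega_a-1)k_s\|_p+\|k_s(\omega_b^*-1)\|_p\le C\|k_s\|_p^{1/2}.$$

By (8), the function $\kappa_s^{a,b}-u_s(a)u_s(b)\,\omega_ak_s\omega_b^*$ equals $g_s^\circ(a,hb)$ when $|h|\ge L$. At each of the finitely many other points, its absolute value is at most $Cu_s(a)u_s(b)$. By Lemma 6, its $\ell^1$ norm is at most $Cu_s(a)u_s(b)$. Since $\|k_s\|_p\ge k_s(e)\ge1$, the lemma follows. ∎

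## 5. Theorem B for divergent walks

Assume that the walk is divergent and that all parabolic subgroups are amenable.

**Lemma 9.** *For each $H\in\mathcal P$, the ratio $\beta_H(s)/I(s)$ has a limit $\gamma_H\in(0,\infty)$ as $s\to0$.*

*Proof.* Put $w_s=\sum_{a\in T}(f_s^a)^*f_s^a$. This is a positive measure on $H$ of mass $\beta(s)$. Write $x=h'a$ in the sum $g_s^2(h)=\sum_xg_s(x,e)g_s(x,h)$, and use (8). This gives $g_s^2|_H=k_sw_sk_s$, that is,
$$w_s=(z-q_s)\,(g_s^2|_H)\,(z-q_s).$$
The outer factors converge in $\ell^1$. The functions $g_s^2/I(s)$ are bounded by $1$ and converge pointwise, by Proposition 3. So $w_s/I(s)$ converges pointwise.

By Lemma 6 and (9), the measures $w_s/I(s)$ have bounded first moments. Their masses therefore converge. The limit is finite and positive by (9). ∎

For $H\in\mathcal D$, integrating (10) now gives $\varepsilon_H(s)\sim\gamma_Hm(s)$. By (14),
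$$\tau(k_{H,s}^3)\sim3\int_0^\infty\frac{N_H(t)}{(\varepsilon_H(s)+t)^4}\,dt.$$
By Lemma 7, this is equivalent to a positive multiple of $m^{-1/2}$ if $d_H=5$, and of $\log(1/m)$ if $d_H=6$. It is bounded if $d_H\ge7$. For $H\notin\mathcal D$, the quantity $\tau(k_{H,s}^3)\le\varepsilon_H(0)^{-3}$ is also bounded.

If $d\ge7$, condition (1) therefore holds, and Theorem A applies.

Suppose that $d\in\{5,6\}$. Each non-wide orbit of triples has a representative with $D_1$-centre $e$. By (A1), these orbits contribute $O(I(s)^3)$ to $\tau(g_s^3)$. By (6), Lemma 8 and Hölder's inequality, the orbits that are wide along a coset of $H$ contribute
$$\sum_{a,b,c\in T_H}\tau\big(\kappa_s^{a,b}\kappa_s^{b,c}\kappa_s^{c,a}\big)=\beta_H(s)^3\Big(\tau(k_{H,s}^3)+O\big(\tau(k_{H,s}^3)^{5/6}\big)\Big).$$
Consequently,
$$Q(s)\sim\sum_{H\in\mathcal D,\ d_H=d}\gamma_H^3\,\tau(k_{H,s}^3).$$
This is equivalent to a positive multiple of $m^{-1/2}$ if $d=5$, and of $\log(1/m)$ if $d=6$. Lemma 5 gives the stated rates. ∎

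## 6. Convergent walks

Assume now that the walk is convergent and that all parabolic subgroups are amenable. By (9), each $\beta_H$ is finite. Write $u_H=u_{H,0}$.

Put $S_n=\sum_{\ell(x)=n}g_0(x)^2$. By (A1), $S_{i+j}\le CS_iS_j$. Convergence gives $S_n\to0$, so $S_n$ decays exponentially.

Let $B$ be the word ball of radius $r$, and put $B_H=B\cap T_H$. For operators depending on $r$ and $s$, write $A\approx A'$ if
$$\lim_{r\to\infty}\ \limsup_{s\to0}\|A-A'\|=0.$$

### 6.1. Approximating the resolvent

**Lemma 10.** *Let $U=B^{-1}B\cup\bigcup_{H\in\mathcal P}B_H^{-1}HB_H$. Then $sg_s\approx s\,g_s|_U$.*

*Proof.* Let $\mathcal P'$ consist of $\mathcal P$ and the trivial subgroup. For $H\in\mathcal P$, call $(a,h,b)$ *reduced* if $a,b\in T_H$, $h\in H$ and $|h|\ge L$. For the trivial subgroup, call $(a,e,b)$ reduced if $e$ is $D_1$-between $a$ and $b$.

By Lemma 2(d) and (6), every solution of $w_1w_2w_3=e$ can be written, for some $H\in\mathcal P'$, as
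$$w_1=a^{-1}h_1b,\qquad w_2=b^{-1}h_2c,\qquad w_3=c^{-1}h_3a,$$
where $h_1h_2h_3=e$ and all three decompositions are reduced.

In a reduced decomposition $w=a^{-1}hb$, both $a^{-1}$ and $a^{-1}h$ are within $D_1+D_0$ of a fixed $[e,w]$. So once $w$ and either $\ell(a)$ or $\ell(b)$ are given, the number of reduced decompositions is bounded by a constant.

Let $f_1=g_s|_{\Gamma\setminus U}$, and let $f_2,f_3\ge0$ be unit vectors of $\ell^2(\Gamma)$. For $H\in\mathcal P'$, put $f_i^{a,b}(h)=f_i(a^{-1}hb)$ if $(a,h,b)$ is reduced, and $f_i^{a,b}(h)=0$ otherwise. Young's inequality on $H$ gives
$$\sum_{w_1w_2w_3=e}f_1(w_1)f_2(w_2)f_3(w_3)\le\sum_{H\in\mathcal P'}\sum_{a,b,c}|f_1^{a,b}|_1\,|f_2^{b,c}|_2\,|f_3^{c,a}|_2 .$$

Fix $H$, $\ell(a)=i$ and $\ell(b)=j$. The corresponding part of the sum is the trace of a product of three matrices. It is at most the product of their Hilbert–Schmidt norms. The last two norms are bounded by a constant, by the bound on the number of decompositions. Taking the supremum over $f_2,f_3$, we obtain
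$$\|f_1\|\le C\sum_{H\in\mathcal P'}\sum_{i,j}\Big(\sum_{\ell(a)=i,\ \ell(b)=j}|f_1^{a,b}|_1^2\Big)^{1/2}.$$

By (A1), (5) and the bound $|k_{H,s}|_1\le1/s$, we have $|f_1^{a,b}|_1\le Cg_0(a)g_0(b)/s$. Moreover, $f_1^{a,b}=0$ if $a,b\in B$. Thus
$$s\|f_1\|\le C\sum_{i,j}\Bigg(\sum_{\substack{\ell(a)=i,\ \ell(b)=j\\(a,b)\notin B\times B}}g_0(a)^2g_0(b)^2\Bigg)^{1/2}.$$
The $(i,j)$ term tends to $0$ as $r\to\infty$, and it is dominated by the summable quantity $\sqrt{S_iS_j}$. ∎

For $H\in\mathcal P$, put $v_H=\sum_{b\in B_H}u_H(b)\,b$. For $H\in\mathcal D$, put
$$E_H=\beta_Hs\,(\beta_Hs+\Delta_H)^{-1},\qquad\phi_H(x)=\frac1{\beta_H}\sum_{b\in T_H}u_H(b)u_H(bx).$$
Then $0<\phi_H(x)\le\phi_H(e)=1$ and $\phi_H(x^{-1})=\phi_H(x)$. Let $E=\operatorname{diag}(E_H)_{H\in\mathcal D}$. Let $V$ be the column with entries $\beta_H^{-1/2}E_H^{1/2}v_H$, $H\in\mathcal D$.

**Proposition 11.** *We have $sg_s\approx V^*V$. For every $x\in\Gamma$, we have $VxV^*\approx\operatorname{diag}(\phi_H(x)E_H)$. In particular, $VV^*\approx E$.*

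Since $\|sg_s\|=1$, the first assertion also shows that $\mathcal D\neq\emptyset$.

*Proof.* Fix $r$. Consider the sets $a^{-1}Hb$ with $H\in\mathcal P$ and $a,b\in B_H$. They have pairwise finite intersections, because stabilizers of distinct cosets do. Hence
$$g_s|_U-\sum_{H\in\mathcal P}\ \sum_{a,b\in B_H}a^{-1}\kappa_{H,s}^{a,b}\,b$$
is bounded and supported in a finite set independent of $s$. Lemma 8 with $p=\infty$ gives, in norm as $s\to0$,
$$s\,g_s|_U=\sum_{H\in\mathcal P}v_H^*(sk_{H,s})v_H+o(1).$$
If $H\notin\mathcal D$, then $\|sk_{H,s}\|\to0$. If $H\in\mathcal D$, then $\varepsilon_H(s)\sim\beta_Hs$ by (10). In that case (12) and the operator monotonicity of inversion give $\|\beta_Hsk_{H,s}-E_H\|\to0$. With Lemma 10, this proves the first assertion.

The $(H,H')$ entry of $VxV^*$ is
$$(\beta_H\beta_{H'})^{-1/2}\sum_{b\in B_H,\ a\in B_{H'}}u_H(b)u_{H'}(a)\,E_H^{1/2}\,(bxa^{-1})\,E_{H'}^{1/2}.$$
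Put $y=bxa^{-1}$. There are two cases.

If $H=H'$ and $y\in H$, then (11) gives $\|(1-y)E_H^{1/2}\|=O(\sqrt s)$. So $E_H^{1/2}yE_H^{1/2}=E_H+o(1)$. The coefficients of these terms have sum tending to $\phi_H(x)$ as $r\to\infty$.

Otherwise, the cosets $H$ and $yH'$ are distinct. Take the partition $\Gamma=Z\sqcup Z'$ of Lemma 2(c), and write $M_Z$ for multiplication by the indicator of $Z$. Then
$$\|E_H^{1/2}yE_{H'}^{1/2}\|\le\|E_H^{1/2}M_Z\|+\|M_{y^{-1}Z'}E_{H'}^{1/2}\|.$$
The set $Z$ is covered by finitely many sets $hT_H$, each a transversal of $H\backslash\Gamma$. Since $E_H$ is left convolution by a function on $H$,
$$M_{hT_H}E_HM_{hT_H}=\tau(E_H)M_{hT_H}.$$
Also, $\tau(E_H)\to N_H(0)=0$ as $s\to0$. So the first norm on the right tends to $0$. The second does too, by the same argument for $H'$. ∎

### 6.2. Proof of Theorem C

Polar decomposition gives $n_{V^*V}(\lambda)=n_{VV^*}(\lambda)$ for $\lambda>0$. By Proposition 11 and min–max, for each $\delta\in(0,\frac12)$ and all small $s$,
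$$n_E(\tfrac12+\delta)\le n_{sg_s}(\tfrac12)\le n_E(\tfrac12-\delta).$$
Put $\widetilde N(t)=\sum_{H\in\mathcal D}N_H(\beta_Ht)$. Then $n_{sg_s}(\frac12)=N(s)$ and $n_E(\lambda)=\widetilde N((\lambda^{-1}-1)s)$. So for every $\delta\in(0,1)$ and all small $s$,
$$\widetilde N((1-\delta)s)\le N(s)\le\widetilde N((1+\delta)s).\tag{15}$$

For $H\in\mathcal D$ we have $\Delta_H=\rho(1-\mu_H)$. Hence
$$\Psi(v):=\int e^{-vt/\rho}\,d\widetilde N(t)=\sum_{H\in\mathcal D}\Psi_H(v/\beta_H).$$
On the other hand, $\rho^{-n}p_n^+(e)=\int_{[0,\rho]}(1-t/\rho)^n\,dN(t)$. Outside any neighbourhood of $0$, this integral is exponentially small. Near $0$, we have $-\log(1-t/\rho)\sim t/\rho$. Integrating by parts and using (15) and (2), we get, for every $\delta\in(0,1)$,
$$\Psi\big((1+\tfrac\delta2)n\big)-O(e^{-cn})\le\frac{p_n(e,e)}{\mathsf p\,\rho^n}\le\Psi\big((1-\tfrac\delta2)n\big)+O(e^{-cn}).$$

We have $\widetilde N(0)=0$, and $\widetilde N(t)>0$ for all $t>0$ by amenability. So for $0<\lambda<\lambda'$, the positive difference $\Psi(\lambda n)-\Psi(\lambda'n)$ decays more slowly than any exponential. Replacing $\delta/2$ by $\delta$ therefore absorbs the error terms.

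The comparison of $\Psi_H$ with $\Phi_H$ follows from (13) and min–max. ∎

### 6.3. Theorem B for convergent walks

Suppose that $d<\infty$. Let $F:[0,\infty)\to[0,1]$ be continuous and vanish on $[0,\frac14]$. Write $F(t)=tF_1(t)$ with $F_1$ continuous.

For large $r$ and then small $s$, each operator $A\in\{sg_s,\,V^*V,\,VV^*,\,E\}$ has norm at most $2$. By Proposition 11 and Lemma 7, it also satisfies
$$n_A(\tfrac14)\le n_E(\tfrac18)\le Cs^{d/2},$$
with $C$ independent of $r$.

By polynomial approximation, the differences $F(sg_s)-F(V^*V)$ and $F_1(VV^*)-F_1(E)$ are $\approx0$. Their support projections have trace at most $2Cs^{d/2}$. So their $\|\cdot\|_1$ norms are $o(s^{d/2})$, in the same iterated limit. Also, $\|F_1(E)\|_1=O(s^{d/2})$.

Now use the identity
$$\tau\big(F(V^*V)\,x\big)=\tau\big(F_1(VV^*)\,VxV^*\big)$$
and Proposition 11. This gives
$$\tau\big(F(sg_s)\,x\big)=\sum_{H\in\mathcal D}\phi_H(x)\,\tau(F(E_H))+o(s^{d/2}).$$
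Neither side involves $r$, so this is an ordinary estimate as $s\to0$. By the definition of $\sigma_x$,
$$\int F\Big(\frac s{s+t}\Big)\,d\sigma_x(t)=\sum_{H\in\mathcal D}(1+\phi_H(x))\,\tau(F(E_H))+o(s^{d/2}).$$

Apply this to continuous functions $F_\pm$ satisfying
$$\mathbf 1_{[1/2+\delta,\infty)}\le F_-\le\mathbf 1_{[1/2,\infty)}\le F_+\le\mathbf 1_{[1/2-\delta,\infty)}.$$
Use the positivity of $\sigma_x$ and Lemma 7, and let $\delta\to0$. We obtain
$$\sigma_x[0,s]\sim s^{d/2}\sum_{H\in\mathcal D,\ d_H=d}c_H\beta_H^{d/2}\,(1+\phi_H(x)).$$
This is condition (a) of Lemma 1, with $\alpha=d/2$, with $\Lambda$ constant, and with $\phi$ a convex combination of the $\phi_H$. The exact rate is therefore $n^{-d/2}$, which completes the proof of Theorem B. ∎
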